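\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newcommand{\DC}{\{-1,1\}^n}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\bs}{bs}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\cube}{cube}

\begin{document}
\title{A Local Nisan Theorem for Block Sensitivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nisan's theorem says that a Boolean function whose block sensitivity is small at
every input has a shallow decision tree. We prove that the theorem localizes. For
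an arbitrary Boolean function $f$, there is a decision tree of depth
$\mathrm{poly}(k,\log(1/\eps))$ that computes $f$ at all inputs of block
sensitivity at most $k$, apart from a set of measure $\eps$. Nothing is assumed
about the other inputs. For fixed $\eps$ the depth is $O(k^3)$, as in the worst-case
bound of Beals et al. The theorem contains the Aaronson--Ambainis simulation
conjecture, recently proved by Turturean, with an exceptional set that is
exponentially small.

The same method gives two theorems about functions whose influences are all at
most $\tau$. (i) For one of the two values, almost every input with that value has
block sensitivity $\Omega(\tau^{-1/3})$. The earlier bound of Eldan, Wigderson and
Wu, which holds for both values, is logarithmic in $1/\tau$. (ii) If the total
influence is $I$, then almost every input of one value has
$\Omega((\tau I)^{-1/2})$ disjoint sensitive blocks of size $O(I)$, and the
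exponent $1/2$ is optimal. In this local sense, every function that is extremal
for the Kahn--Kalai--Linial inequality resembles tribes.
\end{abstract}

\maketitle

\section{Introduction}

Let $f:\DC\to\{0,1\}$, and write $x^B$ for the input $x$ with the coordinates in
$B$ flipped. The block $B$ is \emph{sensitive} at $x$ if $f(x^B)\ne f(x)$. The
\emph{block sensitivity} $\bs(f,x)$ is the largest number of pairwise disjoint
blocks that are sensitive at $x$. Nisan~\cite{Nis} proved that if $\bs(f,x)\le k$
for every $x$, then $f$ has a decision tree of depth $k^4$. Beals et
al.~\cite{BBCMW} improved this to $k^3$. These theorems are the reason that
deterministic, randomized and quantum query complexity are polynomially related
for total functions.

Both proofs use the hypothesis at every point of the cube. At a single input,
small block sensitivity does not even give a small certificate: at the all-ones
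input, majority has block sensitivity $1$ and needs a certificate of size $n/2$.
Our main result is that the inputs of small block sensitivity are nevertheless
easy, whatever $f$ does elsewhere. Throughout, $x$ is a uniformly random input.

\begin{thm}[A simplified version of Theorem~\ref{thm:main}]\label{thm:mainintro}
For every $f:\DC\to\{0,1\}$, every $k\ge1$ and every $\eps\in(0,1)$, there is a
decision tree $\cT$ of depth $(k\log(2/\eps))^{O(1)}$ such that
\[
\PP\bigl[\bs(f,x)\le k\ \text{ and }\ \cT(x)\ne f(x)\bigr]\le\eps .
\]
For fixed $\eps$, depth $O(k^3)$ suffices.
\end{thm}

The depth does not depend on $n$, and majority shows that a power of
$\log(1/\eps)$ is needed. By Markov's inequality, every Boolean function can be
computed on $99\%$ of its inputs with $O((\EE\bs(f,x))^3)$ queries. Another
consequence is that the acceptance probability of a $q$-query quantum algorithm
can be approximated on all but an $\eps$ fraction of the inputs with
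$\mathrm{poly}(q,\log(1/\eps))$ classical queries (Corollary~\ref{cor:quantum}).

We turn to functions with small influences. Put
\[
\Inf_i(f)=\PP[f(x)\ne f(x^{\{i\}})],\qquad \tau=\max_i\Inf_i(f),\qquad
I(f)=\sum_i\Inf_i(f).
\]
Suppose that $f$ has variance $\Omega(1)$. Kahn, Kalai and Linial~\cite{KKL}
showed that $I(f)=\Omega(\log(1/\tau))$. Eldan, Wigderson and Wu~\cite{EWW} deduced
from their ``it ain't over till it's over'' theorem that
$\bs(f,x)=\tilde\Omega(\log(1/\tau))$ at almost every input. The tribes function,
an OR of disjoint ANDs, shows that the logarithm is of the right order. However, it
shows this only at the inputs of value $1$. At an input of value $0$, every tribe
supplies a sensitive block of its own. We prove that there is always such an
exponential gain at one of the two values.

\begin{thm}\label{thm:bsintro}
For every $\eps\in(0,1)$ there is $c_\eps>0$ with the following property. For
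every nonconstant $f:\DC\to\{0,1\}$ with max influence $\tau$, there is
$b\in\{0,1\}$ such that
\[
\PP\bigl[f(x)=b\ \text{ and }\ \bs(f,x)\le c_\eps\,\tau^{-1/3}\bigr]\le\eps .
\]
\end{thm}

Finally, when the total influence is small, the blocks can be taken small too.
Let $\bs_r(f,x)$ be the largest number of disjoint sensitive blocks at $x$ that
have size at most $r$.

\begin{thm}\label{thm:tribesintro}
Let $f:\DC\to\{0,1\}$ be nonconstant, with max influence $\tau$ and total
influence $I$. Let $\eps\in(0,1)$ and $r=\lfloor I/\eps^2\rfloor$. There is
$b\in\{0,1\}$ such that
\[
\PP\Bigl[f(x)=b\ \text{ and }\ \bs_r(f,x)\le \frac{\eps^3}{2\sqrt{\tau I}}\Bigr]
\le\eps .
\]
\end{thm}

This is an inverse theorem for the KKL inequality. Suppose that $f$ has variance
$\Omega(1)$ and that $I(f)=O(\log(1/\tau))$. Then at a typical input of one value
there are $\tau^{-1/2+o(1)}$ disjoint blocks of size $O(\log(1/\tau))$, any one of
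which overturns the outcome, just as for tribes. The exponent $1/2$ cannot be
improved. We do not determine the best exponent in Theorem~\ref{thm:bsintro}; it
lies between $1/3$ and $1/2$.

\subsection*{Context and related works}

Average-case analogues of Nisan's theorem were known under stronger hypotheses
than small block sensitivity. Kahn, Saks and Smyth~\cite{KSS} and Smyth~\cite{Smy}
treated functions that have small \emph{certificates} at most inputs, and thereby
settled conjectures of Rudich and of Tardos. Their proofs rest on Reimer's
work~\cite{Rei} on the van den Berg--Kesten--Reimer (BKR) inequality. Aaronson and
Ambainis~\cite{AA} asked for the analogue for quantum algorithms and for bounded
polynomials. Lovett and Zhang~\cite{LZ} connected that question to
\emph{fractional certificates}, whose least cost at $x$ is the linear programming
relaxation of $\bs(f,x)$~\cite{GSS,Tal}.

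The work closest to ours is Turturean's recent proof of the Aaronson--Ambainis
conjecture~\cite{Tur}; see also the exposition~\cite{BDSTexp} and the short proof
by Huffstutler, Miloschewsky and Podder~\cite{HMP}. Turturean shows that if sets
of $0$-inputs and $1$-inputs, of measures $\delta_0$ and $\delta_1$, have
fractional certificates of cost $k$, then $\tau=\Omega(\delta_0\delta_1/k^2)$. This
leads to decision trees of depth $\mathrm{poly}(k,1/\eps)$.

Theorem~\ref{thm:mainintro} goes further in two ways. First, it assumes only a
bound on the integral quantity $\bs(f,x)$. At a given input, the relaxation is not
bounded by any function of $\bs(f,x)$. For example, if the minimal sensitive
blocks are the lines of a projective plane, then $\bs(f,x)=1$ and the relaxation is
about $\sqrt n$. Second, the dependence on $1/\eps$ is polylogarithmic instead of
polynomial, so the theorem applies to exponentially rare sets of inputs. For
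quantum algorithms with a bounded number of rounds, such a dependence was obtained
by Blanc, Docter, Strassle and Tan~\cite{BDST}. Cakan, Khurana and Tomer~\cite{CKT}
have also strengthened the simulation theorem for quantum algorithms, working with
query weights. We include the quantum corollary as an illustration; our subject is
arbitrary Boolean functions.

As for influences, the inequality of O'Donnell, Saks, Schramm and
Servedio~\cite{OSSS}, together with~\cite{BBCMW}, shows that a function of variance
$\Omega(1)$ has \emph{one} input of block sensitivity $\Omega(\tau^{-1/3})$.
Theorem~\ref{thm:bsintro} gives the same bound at almost every input of one value.
Friedgut's theorem~\cite{Fri} approximates a function of total influence $I$ by a
junta on $2^{O(I)}$ coordinates. It gives no information when $I$ is a large
multiple of $\log n$, whereas Theorem~\ref{thm:tribesintro} remains meaningful up
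to polynomially large $I$.

\subsection*{Our approach}

Call $W$ an \emph{$r$-witness} for $x\in A$ if $x$ cannot leave $A$ by flipping at
most $r$ coordinates outside $W$. Block sensitivity $k$ does not give a small
certificate, but it does give an $r$-witness of size $kr$ for every $r$. Our first
tool says that the dual BKR inequality of~\cite{KSS} remains true for $r$-witnesses,
up to an error of $I(A)/r$. Its proof uses the determinant introduced by
Turturean, evaluated only up to order $r$. Theorem~\ref{thm:tribesintro} follows
from this tool alone.

For the other two theorems the error term is the difficulty. The inputs of large
block sensitivity can make $I(f)$ huge. Moreover, for rare sets the error has to be
small compared with their measure. We deal with both problems by random
restrictions. As in~\cite{EWW}, we think of the alive coordinates as a sparse
random coalition that tries to control the outcome. Given any set $Z$, consider
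the inputs from which such a coalition can almost always reach $Z$. We show that
between $Z$ and this larger set there lies a set of small total influence, even
relative to the measure of the larger set. The main step here is a shattering
argument.

Together the two tools give a statement about control. If a set of measure
$2^{-L}$ has small witnesses, then a sparse random coalition, helped by a few fixed
coordinates, can reach its vicinity from all but a $2^{-L}$ fraction of the cube.
The decision tree queries these fixed coordinates and repeats. If an input of the
opposite value survives many rounds, then disjoint random coalitions produce
many sensitive blocks at it. These blocks overlap slightly, and we use the
witnesses once more to remove the overlaps.

\subsection*{Organization}
Section~\ref{sec:prelim} fixes notation. In Section~\ref{sec:control} we state the
local BKR inequality and study sparse random coalitions. Section~\ref{sec:proofs}
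proves the three theorems and discusses their optimality. The local BKR inequality
is proved in Section~\ref{sec:reimer}, which does not depend on
Sections~\ref{sec:control} and~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection*{General}
We write $\mu$ for the uniform measure on $\DC$, $\log$ for the logarithm to base
$2$, and $x^i$ for $x^{\{i\}}$. For $S\subseteq[n]$ let
\[
\cube(x,S)=\{x^B:B\subseteq S\}.
\]
A set $A\subseteq\DC$ is identified with its indicator function, so that $I(A)$
and $\bs_r(A,x)$ are defined. Note that $I(A)=I(A^c)$ and
\begin{equation}\label{eq:outdeg}
I(A)=2\,\EE\,\#\{i: x\in A,\ x^i\notin A\}.
\end{equation}
A subcube is regarded as a cube on its free coordinates.

\subsection*{Witnesses}
Let $r\ge0$ be an integer. A set $W\subseteq[n]$ is an \emph{$r$-witness for
$x\in A$} if $x^B\in A$ whenever $|B|\le r$ and $B\cap W=\varnothing$. This
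includes the requirement that $x\in A$.

\begin{fact}\label{fact:witness}
If $x\in A$ and $\bs_r(A,x)\le k$, then there is an $r$-witness for $x\in A$ of
size at most $kr$.
\end{fact}

\begin{proof}
Take the union of a maximal family of disjoint sensitive blocks of size at
most~$r$.
\end{proof}

\subsection*{Random subsets}
A \emph{$p$-random set}, denoted $R_p$, contains each coordinate independently with
probability $p$. Thus $\cube(x,R_p)$ is a random restriction through $x$. The
probability of an increasing event is nondecreasing in $p$. The union of
independent copies of $R_p$ and $R_{p'}$ is $p''$-random for some $p''\le p+p'$. If
each coordinate independently receives one of $m$ colors uniformly at random, then
every color class is $(1/m)$-random.

We use two classical results. A \emph{down-set} is a family of sets that is closed
under taking subsets. A set $Y\subseteq\DC$ \emph{shatters} $S$ if every
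assignment to $S$ is the restriction of a point of $Y$. The shattered sets form a
down-set.

\begin{thm}[Margulis--Russo formula, see~\cite{Rus}]\label{thm:russo}
If $\cD$ is a down-set, then
\[
-\frac{d}{dp}\PP[R_p\in\cD]
=\sum_{i}\PP\bigl[R_p\setminus\{i\}\in\cD,\ R_p\cup\{i\}\notin\cD\bigr].
\]
\end{thm}

\begin{thm}[Pajor~\cite{Paj}]\label{thm:pajor}
Every $Y\subseteq\DC$ shatters at least $|Y|$ subsets of $[n]$.
\end{thm}

\section{Sparse Random Coalitions}\label{sec:control}

The following lemma is used in the proof of each of our theorems. We postpone its
proof to Section~\ref{sec:reimer}.

\begin{lem}[Local BKR inequality]\label{lem:bkr}
Let $A,A'\subseteq\DC$, let $r\ge0$ be an integer, and let $x,y$ be independent
and uniform. Then
\[
\PP\bigl[\text{there are disjoint $r$-witnesses for $x\in A$ and $y\in A'$}\bigr]
\le\mu(A\cap A')+\frac{I(A)}{4(r+1)}.
\]
\end{lem}

Letting $r\to\infty$ recovers the inequality of Kahn, Saks and Smyth~\cite{KSS} on
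the cube. To use the lemma with a small $r$, we need sets of small total
influence. The next three subsections construct such sets.

\subsection{Smoothing a set by random restrictions}

Fix $F\subseteq\DC$. Call $S$ \emph{safe} at $x$ if $\cube(x,S)\subseteq F$, and let
$q_p(x)$ be the probability that $R_p$ is safe at $x$. Given $\rho\in(0,1)$, define
\[
h(x)=\frac1\rho\int_0^\rho q_p(x)\,dp,\qquad A_\theta=\{x:h(x)>\theta\}.
\]

\begin{lem}\label{lem:smooth}
If $0<\theta<\eta\le1$, then $\{x:q_\rho(x)\ge\eta\}\subseteq A_\theta\subseteq F$.
For every $x$,
\begin{equation}\label{eq:coarea}
\int_0^1\#\{i:x\in A_\theta,\ x^i\notin A_\theta\}\,d\theta
\le\frac{\mathbf 1_F(x)}{\rho}.
\end{equation}
In particular, for every $\eta\in(0,1]$ there is $\theta\in(0,\eta)$ with
$I(A_\theta)\le 2\mu(F)/(\eta\rho)$.
\end{lem}

\begin{proof}
The sets that are safe at $x$ form a down-set. Hence
$q_\rho\le h\le q_0=\mathbf 1_F$, which gives the inclusions. If $S\cup\{i\}$ is
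safe at $x$, then $S$ is safe at $x^i$. Therefore
\[
q_p(x)-q_p(x^i)\le
\PP\bigl[R_p\setminus\{i\}\text{ is safe at $x$ and }R_p\cup\{i\}\text{ is not}\bigr].
\]
By Theorem~\ref{thm:russo}, the right-hand sides sum to $-\frac{d}{dp}q_p(x)$.
Integrating over $p$ gives
\[
\sum_i\max\{h(x)-h(x^i),0\}\le\frac{q_0(x)-q_\rho(x)}{\rho}.
\]
The sum equals the integral in~\eqref{eq:coarea}. The last assertion follows
from~\eqref{eq:outdeg} by averaging over $\theta\in(0,\eta)$.
\end{proof}

\subsection{Block sensitivity after smoothing}

Smoothing may create new sensitive blocks. The next lemma shows that it creates
few small ones. It is responsible for the exponent $3$ in our results.

\begin{lem}\label{lem:completion}
Let $F\subseteq\DC$ and let $k\ge1$ be an integer. There is $A\subseteq F$ with
$I(A)\le48k$ such that every $x\in F$ with $\bs(F,x)\le k$ lies in $A$ and satisfies
\[
\bs_r(A,x)\le 12k\cdot2^{r/(6k)}\qquad\text{for all }r\ge0 .
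\]
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:smooth} with $\rho=1/(12k)$ and $\eta=1/2$. It gives a set $A$
with $\{q_\rho\ge1/2\}\subseteq A\subseteq F$ and $I(A)\le48k$. Let $x\in F$ with
$\bs(F,x)\le k$. An unsafe set contains a sensitive block, so at most $k$ classes
of any partition of $[n]$ are unsafe at $x$. A random coloring with $12k$ colors
now shows that $q_\rho(x)\ge11/12$. Hence $x\in A$.

Suppose that $B_1,\dots,B_N$ are disjoint sets of size at most $r$ with
$x^{B_j}\notin A$, and that $N>12k\cdot2^{r/(6k)}$. Since $q_\rho(x^{B_j})<1/2$, we
have
\begin{equation}\label{eq:unsafe}
\PP[R_\rho\cup B_j\text{ is unsafe at }x]>1/2\qquad\text{for every }j.
\end{equation}
Put $\gamma=(1-\rho)^r$ and $p=6k/N$. Then $\gamma\ge4^{-\rho r}=2^{-r/(6k)}$, so
$p\le\gamma/2$.

Color $[n]$ with $6k$ colors as follows. Mark each $B_j$ independently with
probability $p$. Give each marked block a single uniformly random color, and give
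every remaining coordinate its own uniformly random color, all independently. Let
$S$ be the class of a fixed color. Let $\mathcal E_j$ be the event that $B_j$ is the
only marked block of this color. These events are disjoint, and each has
probability $\frac1N(1-\frac1N)^{N-1}\ge\frac1{eN}$.

Condition on $\mathcal E_j$. Then $S\supseteq B_j$, and $S$ is $2\rho$-random outside
the blocks. The intersections of $S$ with the other blocks are independent of this
part and of each other. Each other block $B$ is marked with probability at most
$p$, and if it is unmarked then $S\cap B$ is $2\rho$-random in $B$. We claim that
$S\cap B$ stochastically dominates $R_\rho\cap B$. Let $\mathcal G$ be an increasing
family of subsets of $B$ with $\varnothing\notin\mathcal G$, and let
$\pi=\PP[R_\rho\cap B\in\mathcal G]$. Then $\pi\le1-\gamma$. Comparing a
$2\rho$-random set with the union of two $\rho$-random sets, we get
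\[
\PP[S\cap B\in\mathcal G\mid\mathcal E_j]\ge(1-p)\bigl(1-(1-\pi)^2\bigr)
\ge(1-\gamma/2)(1+\gamma)\pi\ge\pi ,
\]
as claimed. Replacing one block at a time, we see that $S$ dominates
$R_\rho\cup B_j$ conditionally on $\mathcal E_j$.

By~\eqref{eq:unsafe}, each color class is therefore unsafe with probability at
least $1/(2e)$. The expected number of unsafe classes is at least $6k/(2e)>k$, a
contradiction.
\end{proof}

\subsection{The inputs from which a coalition can reach a set}

For $Z\subseteq\DC$ and $t\in[0,1)$, define
\[
N_t(Z)=\bigl\{x:\PP[\cube(x,R_t)\cap Z\ne\varnothing]\ge1-t\bigr\}.
\]
This set increases with $Z$ and with $t$, and $N_0(Z)=Z$. The operation $N_t$
commutes with flipping a fixed block. Using two independent coalitions one after
the other shows that
\begin{equation}\label{eq:semigroup}
N_t(N_{t'}(Z))\subseteq N_{t+t'}(Z)\qquad\text{if }t+t'<1.
\end{equation}
Even if $Z$ consists of isolated points, almost all of them lie well inside
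$N_t(Z)$, in the following sense.

\begin{lem}\label{lem:shatter}
Let $Z\subseteq\DC$, $\gamma\in(0,1)$, $\Lambda\ge1$ and
$\rho=\gamma^2/(10\Lambda)$. Then the set
\[
Y=\bigl\{z\in Z:\PP[\cube(z,R_\rho)\subseteq N_\gamma(Z)]<1/2\bigr\}
\]
has measure at most $e^{-\Lambda}$.
\end{lem}

\begin{proof}
Suppose that $\mu(Y)>e^{-\Lambda}$, and let
$m=\lceil4\Lambda/\gamma\rceil\le5\Lambda/\gamma$. Choose $z$ uniformly in $Y$, and
independently choose a $\gamma$-random set $Q$. Form $P\subseteq Q$ by keeping each
element independently with probability $1/(2m)$. Then $P$ is
$(\gamma/2m)$-random, and $\gamma/(2m)\ge\rho$.

Let $\alpha$ be the density of $Y$ in $\cube(z,Q)$. For fixed $Q$, each subcube is
chosen with probability proportional to its density. Hence
$\EE[1/\alpha]\le1/\mu(Y)$, and Jensen's inequality gives
$\EE\ln(1/\alpha)\le\Lambda$.

Let $\cD$ be the down-set of those subsets of $Q$ that are shattered by
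$Y\cap\cube(z,Q)$. By Theorem~\ref{thm:pajor}, a uniformly random subset of $Q$
lies in $\cD$ with probability at least $\alpha$. We now argue as Bollob\'as and
Thomason do~\cite{BT}. Given $z$ and $Q$, the union of $m$ independent copies of
$P$ contains each element of $Q$ independently with probability at most $1/2$. So
the union lies in $\cD$ with probability at least $\alpha$, and when it does, so
does each copy. Hence
\[
\PP[P\in\cD\mid z,Q]\ge\alpha^{1/m}\ge1-\frac{\ln(1/\alpha)}{m},
\qquad\text{and so}\qquad \PP[P\notin\cD]\le\frac\Lambda m\le\frac\gamma4 .
\]
By Markov's inequality, with probability at least $3/4$ the pair $(z,P)$ satisfies
$\PP[P\in\cD\mid z,P]\ge1-\gamma$.

Fix such a pair, and let $x\in\cube(z,P)$. Whenever $P\in\cD$, some point of
$Y\cap\cube(z,Q)$ agrees with $x$ on $P$, so $\cube(x,Q\setminus P)$ meets $Y$. Given
$z$ and $P$, the set $Q\setminus P$ contains each coordinate outside $P$
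independently with probability at most $\gamma$. Therefore
$x\in N_\gamma(Y)\subseteq N_\gamma(Z)$. We have shown that
$\cube(z,P)\subseteq N_\gamma(Z)$ with probability at least $3/4$. Since
$\gamma/(2m)\ge\rho$, this contradicts the definition of $Y$.
\end{proof}

We can now find a set of small total influence between $Z$ and $N_t(Z)$. The first
bound below is for large sets, and the second is for small ones.

\begin{lem}\label{lem:sandwich}
There is an absolute constant $C_0\ge1$ for which the following holds. Let
$Z\subseteq\DC$ be nonempty, let $t\in(0,1)$, and put $\nu=\mu(N_t(Z))$. Then each of
the bounds
\begin{enumerate}
\item[(i)] $I(A)\le2t^{-2}(1-\mu(Z))$,
\item[(ii)] $I(A)\le C_0t^{-2}\nu\ln(e/\nu)$
\end{enumerate}
is satisfied by some set $A$ with $Z\subseteq A\subseteq N_t(Z)$.
\end{lem}

\begin{proof}
(i) Apply Lemma~\ref{lem:smooth} with $F=Z^c$ and $\rho=\eta=t$. Every
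$x\notin N_t(Z)$ has $q_t(x)>t$, so $N_t(Z)^c\subseteq A_\theta\subseteq Z^c$. Take
$A=A_\theta^c$.

(ii) A single smoothing of $N_t(Z)$ may miss the exceptional points of
Lemma~\ref{lem:shatter}. We recover them at finer and finer scales. For $j\ge1$ put
\[
\gamma_j=2^{-j}t,\qquad F_j=N_{2\gamma_j}(Z),\qquad
\Lambda_j=\ln(1/\nu)+3j,\qquad\rho_j=\frac{\gamma_j^2}{10\Lambda_j}.
\]
Let $G_j=\{x:\PP[\cube(x,R_{\rho_j})\subseteq F_j]\ge1/2\}$, and let
$G_0=\varnothing$. By~\eqref{eq:semigroup} we have
$N_{\gamma_j}(F_{j+1})\subseteq F_j$. So Lemma~\ref{lem:shatter}, applied to
$F_{j+1}$, gives
\begin{equation}\label{eq:leftover}
\mu(F_{j+1}\setminus G_j)\le e^{-3j}\nu .
\end{equation}
This also holds for $j=0$, because $F_1=N_t(Z)$.

For $\theta\in(0,1/2)$, let $A_{j,\theta}$ be the set of Lemma~\ref{lem:smooth} for
$F_j$ and $\rho_j$, so that $G_j\subseteq A_{j,\theta}\subseteq F_j$. Let
$A(\theta)=\bigcup_{j\ge1}A_{j,\theta}\subseteq N_t(Z)$. Since the cube is finite and
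$Z\subseteq F_{j+1}$, \eqref{eq:leftover} shows that $Z\subseteq G_j$ for large $j$.
Thus $Z\subseteq A(\theta)$.

Let $x\in A(\theta)$, and let $j$ be least with $x\in A_{j,\theta}$. Then
$x\in F_j\setminus G_{j-1}$, and every edge at $x$ that leaves $A(\theta)$ also leaves
$A_{j,\theta}$. By~\eqref{eq:outdeg}, \eqref{eq:coarea} and~\eqref{eq:leftover}, the
average of $I(A(\theta))$ over $\theta\in(0,1/2)$ is at most
\[
\sum_{j\ge1}\frac{4\mu(F_j\setminus G_{j-1})}{\rho_j}
\le\frac{40\nu}{t^2}\sum_{j\ge1}4^j\Lambda_je^{-3(j-1)}
\le C_0t^{-2}\nu\ln(e/\nu).\qedhere
\]
\end{proof}

\subsection{Reaching a rare set with a few extra coordinates}

Let $L\ge1$ be an integer and let $\rho\in(0,1/2]$. Set
\begin{equation}\label{eq:params}
t=\frac{\rho}{5L},\qquad r=\Bigl\lceil\frac{2C_0L}{t^2}\Bigr\rceil,\qquad
a=5Lr=O(L^4/\rho^2).
\end{equation}
Suppose that every point $u$ of a set $U\subseteq\DC$ comes with a set
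$W(u)\subseteq[n]$ of size at most $s$. For $J\subseteq[n]$ and $d\ge0$ define
\[
Z_d(J)=\{u^B:u\in U,\ |B|\le d,\ B\cap W(u)\subseteq J\}.
\]
Thus we may move a short distance from $u$, but we may change a coordinate of
$W(u)$ only if it belongs to $J$. It is important that the radius $a$
in~\eqref{eq:params} does not depend on $s$.

\begin{prop}\label{prop:force}
If $\mu(U)\ge2^{-L}$, then there is a set $J$ with $|J|\le Lsr/t=O(sL^5/\rho^3)$ such
that
\[
\mu\bigl(N_\rho(Z_a(J))\bigr)\ge1-2^{-L}.
\]
\end{prop}

For $0\le j\le5L$ write $H_j(J)=N_{jt}(Z_{jr}(J))$. These sets increase with $j$ and
with $J$, from $H_0(J)=U$ to $H_{5L}(J)=N_\rho(Z_a(J))$. By~\eqref{eq:semigroup}, we
have $N_t(H_j(J))\subseteq H_{j+1}(J)$. The proposition follows by repeating one
step.

\begin{claim}\label{claim:step}
Let $j\le5L-3$, and suppose that $H_{j+1}(J)\subseteq A\subseteq H_{j+2}(J)$. Then
there is a set $V$ of size at most $sr/t$ such that
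\[
1-\mu(H_{j+3}(J\cup V))\le\frac{I(A)}{4r\,\mu(H_j(J))}.
\]
\end{claim}

\begin{proof}
We first find a small $r$-witness for each $y\in H_j(J)$. For every $S$ such that
$\cube(y,S)$ meets $Z_{jr}(J)$, fix a point $u_S^{B_S}$ of the intersection, written
as in the definition of $Z_{jr}(J)$, and put $W_S=W(u_S)$. For every other $S$ put
$W_S=\varnothing$. Let $S$ be $jt$-random, and define
\[
V(y)=\{i:\PP[i\in W_S]>t/r\}.
\]
These probabilities sum to at most $s$, so $|V(y)|\le sr/t$.

Let $|B|\le r$ and $B\cap V(y)=\varnothing$. With probability at least $1-jt-t$, the
point $u_S$ exists and $B\cap W_S=\varnothing$. In that case
$u_S^{B_S\triangle B}$ lies in both $\cube(y^B,S)$ and $Z_{(j+1)r}(J)$. Hence
$y^B\in H_{j+1}(J)\subseteq A$. So $V(y)$ is an $r$-witness for $y\in A$.

Next let $B\subseteq V(y)$ with $|B|\le r$. Flipping $B$ maps $Z_{(j+2)r}(J)$ into
$Z_{(j+3)r}(J\cup V(y))$. It therefore maps $A\subseteq H_{j+2}(J)$ into
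$H_{j+3}(J\cup V(y))$. Consequently, if $x\notin H_{j+3}(J\cup V(y))$, then
$[n]\setminus V(y)$ is an $r$-witness for $x\in A^c$. Lemma~\ref{lem:bkr}, applied to
the disjoint sets $A^c$ and $A$, gives
\[
\PP\bigl[y\in H_j(J),\ x\notin H_{j+3}(J\cup V(y))\bigr]\le\frac{I(A)}{4r}
\]
for independent uniform $x$ and $y$. Take $V=V(y)$ for the best $y\in H_j(J)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:force}]
We first reach half of the cube. Put $\mu_j=\mu(H_j(\varnothing))$. Since
$\mu_0\ge2^{-L}$ and $\mu_{2L}\le1$, there is $j\le2L-2$ with $\mu_{j+2}\le2\mu_j$.
Apply Lemma~\ref{lem:sandwich}(ii) to $H_{j+1}(\varnothing)$. Here
$2^{-L}\le\nu\le2\mu_j$, so we obtain a set $A$ as in the claim with
$I(A)\le4C_0Lt^{-2}\mu_j\le2r\mu_j$. The claim gives a set $J$ with
$\mu(H_{j+3}(J))\ge1/2$, where $j+3\le2L+1$.

Now suppose that $\eta=1-\mu(H_j(J))\le1/2$ for some $J$ and some $j\le5L-3$. Apply
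Lemma~\ref{lem:sandwich}(i) to $H_{j+1}(J)$. We obtain a set $A$ as in the claim
with $I(A)\le2t^{-2}\eta$, and the claim gives
\[
1-\mu(H_{j+3}(J\cup V))\le\frac{\eta}{rt^2}\le\frac\eta2 .
\]
After $L-1$ such steps the complement has measure at most $2^{-L}$, and the index
is at most $2L+1+3(L-1)<5L$. The claim has been used $L$ times, so $|J|\le Lsr/t$.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

We begin with the quantitative form of Theorem~\ref{thm:mainintro}. We have not
tried to optimize the exponent $13$.

\begin{thm}[Local Nisan theorem]\label{thm:main}
There is an absolute constant $C$ for which the following holds. For every
$f:\DC\to\{0,1\}$, every integer $k\ge1$ and every $\eps\in(0,1)$, there is a
deterministic decision tree $\cT$ of depth at most
\[
\min\bigl\{C\,(k\log(2/\eps))^{13},\ 2^{C/\eps^2}k^3\bigr\}
\]
such that $\PP[\bs(f,x)\le k\text{ and }\cT(x)\ne f(x)]\le\eps$.
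\end{thm}

For $b\in\{0,1\}$ put
\begin{equation}\label{eq:Ub}
U_b=\{x:f(x)=b,\ \bs(f,x)\le k\}.
\end{equation}
Both trees follow the plan of~\cite{Nis,BBCMW}: query a set that is associated
with the $0$-inputs, repeat, and charge the rounds to sensitive blocks of a
$1$-input.

\begin{proof}[Proof of the first bound]
Let $L$ be a positive integer to be chosen later. Let $m=4k$ and $\rho=1/m$, and
take $a$ from~\eqref{eq:params}. For every $u\in U_0$, use Fact~\ref{fact:witness} to
fix an $(ma)$-witness $W(u)$ for $u\in f^{-1}(0)$, of size at most $s=kma$. Let
$T=4ms$.

\medskip
\noindent\fbox{\begin{minipage}{0.96\textwidth}
\textbf{The decision tree $\cT$.} Repeat the following $T$ times, and then output
$0$.
\begin{itemize}
\item Let $\mathcal C$ be the subcube of inputs that agree with the answers so far.
\item If $U_0$ has density less than $2^{-L}$ in $\mathcal C$, stop and output $1$.
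\item Otherwise apply Proposition~\ref{prop:force} inside $\mathcal C$ to the set
$U_0\cap\mathcal C$, with each $W(u)$ restricted to the free coordinates. Query the
resulting set $J$.
\end{itemize}
\end{minipage}}
\medskip

The tree errs on $U_0$ only at leaves where $U_0$ has density less than $2^{-L}$.
These errors have measure at most $2^{-L}$.

Call $x$ \emph{exceptional} if, in some round, it lies outside the set
$N_\rho(Z_a(J))$ of that round, formed inside $\mathcal C$. The exceptional inputs
have measure at most $T2^{-L}$. Suppose that $x$ is not exceptional, that $f(x)=1$,
and that $\cT(x)=0$. We show that $\bs(f,x)>k$.

Let $J_1,\dots,J_T$ be the sets queried on $x$. They are pairwise disjoint. Color
$[n]$ at random with $m$ colors, and let $S_1,\dots,S_m$ be the classes.
Independently of this, choose independent uniform indices $j_1,\dots,j_m\in[T]$.
Fix $\ell\in[m]$. The set $S_\ell$ is $\rho$-random and $x$ is not exceptional. So with
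probability at least $1-\rho\ge3/4$ there are $u_\ell\in U_0$ and
$B_\ell\subseteq[n]$ such that
\[
u_\ell^{B_\ell}\in\cube(x,S_\ell),\qquad |B_\ell|\le a,\qquad
E_\ell:=B_\ell\cap W(u_\ell)\subseteq J_{j_\ell}.
\]
Choose them as a function of $(S_\ell,j_\ell)$. If they do not exist, put
$E_\ell=\varnothing$.

Call $\ell$ \emph{good} if $u_\ell$ exists and $W(u_\ell)$ is disjoint from
$J_{j_{\ell'}}$ for all $\ell'\ne\ell$. The set $W(u_\ell)$ meets at most $s$ of
$J_1,\dots,J_T$, and the indices $j_{\ell'}$ are independent of $(S_\ell,j_\ell)$.
Hence $\ell$ is good with probability at least $3/4-ms/T=1/2$. Fix an outcome with at
least $m/2=2k$ good indices.

Let $\ell$ be good. The point $u_\ell^{B_\ell\setminus E_\ell}$ differs from $x$ only
inside $S_\ell\cup E_\ell$. Obtain $z_\ell$ from this point by resetting all
coordinates in $\bigcup_{\ell'\ne\ell}E_{\ell'}$ to their values in $x$. Then $z_\ell$
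differs from $u_\ell$ in at most $ma$ coordinates. None of them lies in $W(u_\ell)$,
by the definition of $E_\ell$ and because $\ell$ is good. Thus $f(z_\ell)=0$. The
coordinates where $z_\ell$ and $x$ differ therefore form a sensitive block, which is
contained in
\[
(S_\ell\cup E_\ell)\setminus\bigcup_{\ell'\ne\ell}E_{\ell'} .
\]
These sets are pairwise disjoint. Indeed, a common element of the sets for $\ell$
and $\ell'$ lies in neither $E_\ell$ nor $E_{\ell'}$, and hence lies in
$S_\ell\cap S_{\ell'}=\varnothing$. So $\bs(f,x)\ge2k>k$.

It follows that the error of $\cT$ on $U_0\cup U_1$ is at most $(T+1)2^{-L}$. The
parameters are
\[
a=O(k^2L^4),\qquad s=O(k^4L^4),\qquad T=O(k^5L^4),\qquad |J|=O(k^7L^9).
\]
Thus the error is at most $\eps$ for some $L=O(\log(2k/\eps))$. The depth is
$O(k^{12}L^{13})$, which is $O((k\log(2/\eps))^{13})$.
\end{proof}

\begin{proof}[Proof of the second bound]
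Let $A\subseteq f^{-1}(1)$ be given by Lemma~\ref{lem:completion}, and put
\begin{equation}\label{eq:rK}
r=\lfloor24k/\eps^2\rfloor,\qquad K=12k\cdot2^{4/\eps^2}.
\end{equation}
Then $I(A)/(4(r+1))\le\eps^2/2$. Every $x\in U_1$ lies in $A$ and has
$\bs_r(A,x)\le K$. At a point $y\in U_0$, a block that is sensitive for $A$ is also
sensitive for $f$. So there is an $r$-witness $W(y)$ for $y\in A^c$ of size at most
$kr$.

Run the following randomized algorithm on a uniform input $x$ for
$T=\lceil2K/\eps^2\rceil$ rounds. In round $j$, sample $y_j$ uniformly from the
current subcube $\mathcal C_j$, and query $W(y_j)$ if $y_j\in U_0$. Call the round
\emph{successful} if $x\in U_1$ and the newly queried coordinates contain a block $B$
with $|B|\le r$ and $x^B\notin A$. Blocks from different rounds are disjoint, so at
most $K$ rounds are successful.

Given the history before round $j$, the points $x$ and $y_j$ are independent and
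uniform in $\mathcal C_j$. Let $\delta_{b,j}$ be the density of $U_b$ in $\mathcal C_j$.
Suppose that $x\in U_1$, $y_j\in U_0$ and the round is not successful. Then, inside
$\mathcal C_j$, the complement of $W(y_j)$ and $W(y_j)$ itself give disjoint
$r$-witnesses for $x\in A$ and $y_j\in A^c$. The total influence of $A$ inside
$\mathcal C_j$ is the conditional expectation of the number of free coordinates that
are sensitive at $x$, so its mean is at most $I(A)$. By Lemma~\ref{lem:bkr},
\[
\EE[\delta_{0,j}\delta_{1,j}]\le\PP[\text{round $j$ is successful}]+\eps^2/2 .
\]
Hence $\EE[\delta_{0,j}\delta_{1,j}]\le K/T+\eps^2/2\le\eps^2$ for some $j\le T$. Stop
before this round, and output the value $b$ with the larger $\delta_{b,j}$. The error
on $U_0\cup U_1$ is
$\EE\min_b\delta_{b,j}\le\sqrt{\EE[\delta_{0,j}\delta_{1,j}]}\le\eps$. Fixing the
internal randomness gives a deterministic tree of depth at most
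$Tkr\le2^{C/\eps^2}k^3$.
\end{proof}

\subsection*{Optimality of our results}

Consider majority on an odd number $n$ of bits. If at least $3n/4$ coordinates of
$x$ are equal, then every sensitive block has more than $n/4$ elements, so
$\bs(f,x)\le3$. Every leaf of a tree of depth at most $n/4$ contains such inputs of
both values. So for $k=3$ and $\eps=2^{-n-1}$, the depth in Theorem~\ref{thm:main}
must be $\Omega(\log(1/\eps))$.

Theorems~\ref{thm:bsintro} and~\ref{thm:tribesintro} cannot hold for both values,
because the $1$-inputs of tribes have certificates of size $O(\log(1/\tau))$. To
bound the exponents, let $g=2^w$, and let $\ell$ be the least integer with
$\pi:=(1-1/g)^\ell\le1/g$. Then $\ell=\Theta(gw)$ and $\pi\ge1/(2g)$. Consider the
read-once formula
\[
f=\mathrm{AND}_g\circ\mathrm{OR}_\ell\circ\mathrm{AND}_w .
\]
Its mean is $(1-\pi)^g\in[1/4,e^{-1/2}]$. Every variable has influence
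\[
\tau=2^{1-w}(1-1/g)^{\ell-1}(1-\pi)^{g-1}=\Theta(g^{-2}),
\]
so $I=g\ell w\tau=\Theta(w^2)$. Every $1$-input has a certificate of size $gw$, and
every $0$-input has one of size $\ell$. Hence
$\bs(f,x)=O(\tau^{-1/2}\log(1/\tau))$ at every input. So
Theorem~\ref{thm:tribesintro} is tight up to a factor $O(\log^2(1/\tau))$, and the
exponent in Theorem~\ref{thm:bsintro} cannot exceed $1/2$.

\subsection{Quantum speedups need very sparse promises}

\begin{cor}\label{cor:quantum}
Let $p:\DC\to[0,1]$ and $\eta,\eps\in(0,1)$, and let $k\ge1$ be an integer. Suppose
that at every $x$ there are at most $k$ disjoint blocks $B$ with
$|p(x^B)-p(x)|\ge\eta$. Then a decision tree of depth
$O\bigl(\eta^{-1}(k\log\frac{2}{\eta\eps})^{13}\bigr)$ approximates $p$ to within
$2\eta$ on all but an $\eps$ fraction of the inputs.
\end{cor}

\begin{proof}
For each integer $j$ with $1\le j\le1/\eta$, let $f_j$ be the indicator of
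$\{p>j\eta\}$. If $|p(x)-j\eta|\ge\eta$, then $\bs(f_j,x)\le k$. Let $\cT_j$ be the tree
of Theorem~\ref{thm:main} for $f_j$, with error $\eta\eps$. Outside a set of measure
$\eps$, we have $\cT_j(x)=1$ for all $j$ with $j\eta\le p(x)-\eta$, and $\cT_j(x)=0$ for
all $j$ with $j\eta\ge p(x)+\eta$. For such $x$, the number $\eta\sum_j\cT_j(x)$ is
within $2\eta$ of $p(x)$.
\end{proof}

By the hybrid argument of Bennett et al.~\cite{BBBV}, the acceptance probability
of a $q$-query quantum algorithm satisfies the hypothesis with $k=O(q^2/\eta^2)$.
Suppose that such an algorithm computes, with bounded error, a partial function
whose domain has measure $\delta$. Then $\mathrm{poly}(q,\log(2/\delta))$ classical
queries compute the function on $99\%$ of its domain.

\subsection{Functions of small total influence resemble tribes}

Theorems~\ref{thm:bsintro} and~\ref{thm:tribesintro} both come from the following
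inequality. It is a counterpart, for integral packings of small blocks, of
Turturean's inequality for fractional certificates.

\begin{prop}\label{prop:twosided}
Let $f:\DC\to\{0,1\}$ have max influence $\tau$, let $r\ge0$ be an integer, and let
$k_0,k_1>0$. For $b\in\{0,1\}$, suppose that $X_b\subseteq A_b\subseteq f^{-1}(b)$ and
that $\bs_r(A_b,x)\le k_b$ for all $x\in X_b$. Then
\[
\mu(X_0)\mu(X_1)\le\frac{I(A_1)}{4(r+1)}+\sqrt{k_0k_1r\tau}.
\]
\end{prop}

\begin{proof}
For $y\in X_0$, let $W(y)$ be an $r$-witness for $y\in A_0$ of size at most $k_0r$.
For other $y$, let $W(y)=\varnothing$. Take independent uniform points
$x,y_1,\dots,y_T$, and put $J_j=\bigcup_{l<j}W(y_l)$. Call $j$ \emph{successful} if
$x\in X_1$ and there is $B\subseteq W(y_j)\setminus J_j$ with $|B|\le r$ and
$x^B\notin A_1$. The sets $W(y_j)\setminus J_j$ are disjoint, so at most $k_1$ indices
are successful.

Fix $j$, and condition on $J=J_j$, which is independent of $(x,y_j)$. Condition
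further on the restrictions $\xi$ of $x$ and $\xi'$ of $y_j$ to $J$. On the
remaining coordinates, consider the sets
\[
A=\{z:(\xi,z)\in A_1\},\qquad A'=\{z:(\xi',z)\in A_0\}.
\]
Suppose that $x\in X_1$, $y_j\in X_0$ and $j$ is not successful. Then
$[n]\setminus(J\cup W(y_j))$ and $W(y_j)\setminus J$ are disjoint $r$-witnesses for
the remaining parts of $x$ and $y_j$ to lie in $A$ and $A'$. We apply
Lemma~\ref{lem:bkr} and average over $\xi$ and $\xi'$. We have $\EE I(A)\le I(A_1)$.
Resampling the coordinates of $J$ one at a time gives
\[
\EE\,\mu(A\cap A')\le\tfrac12\,\PP[f(\xi,z)\ne f(\xi',z)]\le\frac{|J|\tau}{4}
\le\frac{(j-1)k_0r\tau}{4}.
\]
Therefore
\[
\mu(X_0)\mu(X_1)\le\PP[j\text{ is successful}]+\frac{I(A_1)}{4(r+1)}
+\frac{(j-1)k_0r\tau}{4}.
\]
After averaging over $j\in[T]$, the first and last terms contribute at most
$k_1/T+(T-1)k_0r\tau/8$. Choose $T=\lceil2\sqrt{k_1/(k_0r\tau)}\,\rceil$, or let
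$T\to\infty$ if $r\tau=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tribesintro}]
Let $k_0=k_1=\eps^3/(2\sqrt{\tau I})$, let $A_b=f^{-1}(b)$, and let $X_b$ be the set
of $x\in A_b$ with $\bs_r(f,x)\le k_b$. Since $r\le I/\eps^2<r+1$,
Proposition~\ref{prop:twosided} gives $\mu(X_0)\mu(X_1)\le\eps^2/4+\eps^2/2$. So one
of the two sets has measure at most $\eps$.
\end{proof}

\subsection{Block sensitivity is polynomially large at one value}

\begin{proof}[Proof of Theorem~\ref{thm:bsintro}]
Let $k=\lfloor c_\eps\tau^{-1/3}\rfloor$. A nonconstant function has block
sensitivity at least $1$ everywhere, so we may assume that $k\ge1$. Define $U_b$
by~\eqref{eq:Ub}, and define $r$ and $K$ by~\eqref{eq:rK}. Let $A_b$ be given by
Lemma~\ref{lem:completion} for $F=f^{-1}(b)$. Then $U_b\subseteq A_b$, and
$\bs_r(A_b,x)\le K$ for $x\in U_b$. By Proposition~\ref{prop:twosided},
\[
\mu(U_0)\mu(U_1)\le\frac{\eps^2}{2}+K\sqrt{r\tau}
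\le\frac{\eps^2}{2}+\frac{60\cdot2^{4/\eps^2}}{\eps}\,c_\eps^{3/2}.
\]
This is at most $\eps^2$ if $c_\eps$ is small enough, and then
$\min_b\mu(U_b)\le\eps$.
\end{proof}

\section{Local Witnesses and Reimer's Inequality}\label{sec:reimer}

It remains to prove Lemma~\ref{lem:bkr}. As in~\cite{Rei,KSS}, we first treat
antipodal pairs, and then sum over subcubes. The matrix below, the factorization
of its determinant in Lemma~\ref{lem:det}, and the identity~\eqref{eq:cancel} are
due to Turturean~\cite{Tur}; our presentation is close to that of~\cite{HMP}. In
those works the column operations use subcubes that lie entirely in $A$. What we
add is that they can be carried out modulo $t^{r+1}$, where only the points within
distance $r$ matter, and that the second set may overlap $A$.

\subsection{A determinant that vanishes to low order}

Let $e_x$, for $x\in\DC$, be the standard basis of the space of functions on the
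cube. Let $\sigma_i$ be the linear map with $\sigma_ie_x=e_{x^i}$. These maps
commute, and $\sigma_i^2=1$. For an indeterminate $t$, we therefore have
\begin{equation}\label{eq:cancel}
(t+\sigma_i)(1-t\sigma_i)=(1-t^2)\sigma_i .
\end{equation}
Let $\Gamma=\prod_{i=1}^n(t+\sigma_i)$. Its entry at $(x^B,x)$ is $t^{n-|B|}$. Fix a
nonempty $A\subseteq\DC$, and let $M$ be the submatrix of $\Gamma$ with rows and
columns in $A$. Let $\partial A$ be the set of edges of the cube with exactly one
endpoint in $A$.

\begin{lem}[Turturean]\label{lem:det}
The polynomial $\det M$ is nonzero, and its order of vanishing at $t=0$ is at most
$|\partial A|$.
\end{lem}

\begin{proof}
The diagonal entries of $M$ equal $t^n$, and the other entries have lower degree.
So $\det M$ is monic of degree $n|A|$.

For a moment, use a separate indeterminate $t_i$ in the $i$th factor of $\Gamma$.
Let $m_i$ be the number of edges $\{x,x^i\}$ that lie inside $A$. These edges are
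disjoint. For each of them, choose an endpoint $x$ and subtract $t_i$ times column
$x^i$ from column $x$. By~\eqref{eq:cancel}, the new column is divisible by
$1-t_i^2$. So $(1-t_i^2)^{m_i}$ divides the determinant. These divisors are pairwise
coprime in $\RR[t_1,\dots,t_n]$, so their product divides it too.

Setting every $t_i$ equal to $t$, we get $\det M=(1-t^2)^{\sum_im_i}P(t)$, where $P$
is a nonzero polynomial of degree $n|A|-2\sum_im_i=|\partial A|$. The first factor
does not vanish at $t=0$.
\end{proof}

\subsection{Antipodal pairs}

\begin{thm}[Local Reimer inequality]\label{thm:reimer}
Let $A,A'\subseteq\DC$ and let $r\ge0$ be an integer. Let $X$ be the set of all $x$
for which there are disjoint $r$-witnesses for $x\in A$ and $-x\in A'$. Then
\[
|X|\le|A\cap A'|+\frac{|\partial A|}{r+1}.
\]
\end{thm}

\begin{proof}
We may assume that $A$ is nonempty. Let $x\in X$, and let $W$ and $W'$ be disjoint
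$r$-witnesses for $x\in A$ and $-x\in A'$, respectively. Define
\[
v_x=\prod_{i\in W'}(1-t\sigma_i)\,e_x=\sum_{B\subseteq W'}(-t)^{|B|}e_{x^B}.
\]
Every $B$ in this sum avoids $W$. So, modulo $t^{r+1}$, the vector $v_x$ is supported
on $A$. By~\eqref{eq:cancel},
\[
\Gamma v_x=(1-t^2)^{|W'|}\prod_{i\in W'}\sigma_i\prod_{i\notin W'}(t+\sigma_i)\,e_x
=(1-t^2)^{|W'|}\sum_{B\cap W'=\varnothing}t^{|B|}e_{(-x)^B}.
\]
So, modulo $t^{r+1}$, the vector $\Gamma v_x$ is supported on $A'$. Let $\bar v_x$ be
the restriction of $v_x$ to $A$. Modulo $t^{r+1}$, the vector $M\bar v_x$ equals the
restriction of $\Gamma v_x$ to $A$, and hence is supported on $A\cap A'$.

Let $G$ be the $A\times A$ matrix whose column $x$ is $\bar v_x$ for $x\in X$, and is
$e_x$ for $x\in A\setminus X$. At $t=0$ it is the identity matrix. So $\det(MG)$ and
$\det M$ vanish to the same order at $t=0$. Expand $\det(MG)$ as a sum over
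permutations. In each term, at most $|A\cap A'|$ of the columns in $X$ are matched
with rows in $A\cap A'$. Every other column in $X$ contributes an entry that is
divisible by $t^{r+1}$. The order of vanishing is therefore at least
$(r+1)(|X|-|A\cap A'|)$. By Lemma~\ref{lem:det}, it is at most $|\partial A|$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:bkr}}

Let $\Delta=\{i:x_i\ne y_i\}$ and $\mathcal C=\cube(x,\Delta)$. The set $\Delta$ is
$(1/2)$-random and independent of $x$. Given $\mathcal C$, the point $x$ is uniform in
$\mathcal C$, and $y$ is its antipode in $\mathcal C$. If we intersect disjoint
$r$-witnesses for $x\in A$ and $y\in A'$ with $\Delta$, we get disjoint $r$-witnesses
inside $\mathcal C$ for $x\in A\cap\mathcal C$ and $y\in A'\cap\mathcal C$. Apply
Theorem~\ref{thm:reimer} inside $\mathcal C$, divide by $|\mathcal C|$, and take the
expectation. The probability in the lemma is at most
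\[
\PP[x\in A\cap A']+\frac1{r+1}\sum_{i=1}^n\PP[i\in\Delta,\ x\in A,\ x^i\notin A]
=\mu(A\cap A')+\frac{I(A)}{4(r+1)},
\]
where the equality follows from~\eqref{eq:outdeg}. \qed

\end{document}
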